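\documentclass[a4paper,12pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{indentfirst}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Poly}{\operatorname{Poly}}

\title{Generic Newhouse maps lie on Newhouse leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Newhouse laminations are known to pass through specially constructed maps with infinitely many sinks. We show that such leaves pass through the generic ones. In spaces of real polynomial maps and H\'enon maps, and in every analytic family whose eigenvalues vary independently, a residual subset of the Newhouse domain is covered by holomorphic discs of codimension two along which infinitely many sinks persist. There are Newhouse laminations of full packing dimension. In a dense open part of the Newhouse domain the maps with infinitely many sinks form a locally arcwise connected set. For the quadratic H\'enon family, the other maps in this part form a zero-dimensional set.
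\end{abstract}

\section{Introduction}

An attractor can only be observed if it withstands some changes of the system. A single sink withstands all small changes. Newhouse discovered that dissipative surface maps may have infinitely many sinks, and that this happens for a residual set of maps in an open region, now called the Newhouse domain \cite{N1,N2,Ro}. His argument says nothing about the joint stability of these sinks, because each new one is obtained in a much smaller set of parameters than the previous one.

Benedicks, Martens and Palmisano \cite{BMP} constructed maps whose infinitely many sinks do move together along manifolds of codimension two. Martens, Palmisano and Tao \cite{MPT} extended these manifolds to complex polynomial maps, and asked whether all relevant attractors survive along manifolds of finite codimension. As pointed out in \cite{BMP}, the construction reaches only a small part of the maps with infinitely many sinks. It leaves open whether this stability is a feature of the Newhouse phenomenon or only of some examples.

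We prove that it is a feature of the phenomenon. A \emph{Newhouse leaf} is a holomorphic disc of codimension two in the complexified parameter space, whose real part is a real analytic submanifold of codimension two, and along which infinitely many distinct sinks continue holomorphically. By a \emph{H\'enon map of degree $d$} we mean $(x,y)\mapsto(p(x)-by,x)$, where $0<|b|<1$ and $p(x)=\pm x^d+O(x^{d-2})$ is a real polynomial. The Newhouse domain of a family is defined in Section 2.

\paragraph{Theorem A.} Consider the H\'enon maps of degree $d\ge3$, or an open set of maps in $\Poly_d(\R^2)$, $d\ge2$, restricted to a domain which they embed. A generic map in the Newhouse domain lies on a Newhouse leaf.
\vskip .2cm

The quadratic H\'enon family has two parameters, so its leaves are points. Here the phenomenon survives along curves, provided that the sinks are allowed to change on the way.

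\paragraph{Theorem B.} The Newhouse domain of the quadratic H\'enon family has a dense open subset $\mathcal N'$ in which the maps with finitely many sinks form a zero-dimensional set. In particular, every arc in $\mathcal N'$ contains a map with infinitely many sinks. Any two maps with infinitely many sinks in a connected open subset of $\mathcal N'$ are joined, in that subset, by an arc of such maps.
\vskip .2cm

Both statements are instances of a general theorem. Its hypothesis, Definition \ref{indep}, asks that the two eigenvalues of a saddle are not functionally dependent.

\paragraph{Theorem C.} Let $F$ be an analytic family with $D\ge2$ parameters and independent eigenvalues, and let $\mathcal N$ be its Newhouse domain.
\begin{enumerate}
\item A residual subset of $\mathcal N$ is covered by Newhouse leaves.
\item Every nonempty open subset of $\mathcal N$ contains the real part of a lamination by Newhouse leaves, homeomorphic to a Cantor set times a polydisc, and this real part has packing dimension $D$.
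\item There is a dense open set $\mathcal N'\subset\mathcal N$ in which the parameters with finitely many sinks have topological dimension at most $D-2$. Any two parameters with infinitely many sinks in a connected open subset of $\mathcal N'$ are joined, in that subset, by an arc of such parameters.
\end{enumerate}

It is conjectured in \cite{BMP} that unfoldings with $D$ parameters contain Newhouse laminations of Hausdorff dimension $D$. Part (2) proves this for our families with packing dimension in place of Hausdorff dimension. We do not prove the conjecture itself. Nor do we assert that all the sinks of a generic map persist along its leaf, that the leaves in (1) are disjoint, or that codimension two is optimal.

Simultaneous continuation of infinitely many sinks was studied earlier in \cite{CCE}, along infinite-dimensional manifolds of smooth maps. In one-parameter unfoldings the parameters with infinitely many sinks have Hausdorff dimension at least $1/2$ \cite{BDS}. There are open sets of smooth families in which, generically, all or almost all parameters have infinitely many sinks \cite{Be,BB2}; these results do not concern area-contracting surface diffeomorphisms. For such maps, Mints and Turaev \cite{MT} show that a dense set of smooth families has an open set of such parameters. In these works the family is perturbed. In ours it is given in advance.

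We end with a description of the proof. The sinks come from the rescaling of Gavrilov and Shilnikov \cite{GS}. As in \cite{BMP}, and in the spirit of \cite{GST}, we make a sink coexist with a new tangency by adjusting the Palis invariant $\theta=-\log\lambda/\log\mu$ of a saddle \cite{Pa}. Thickness, which is not used in \cite{BMP}, then lets us continue the construction through a dense set of parameters. The difficulty is to keep the size of the leaves. The disc on which our sink and tangency coexist is within $O(1/n)$ of a level set of $\theta$, but the sink survives only exponentially close to it. So the next step cannot use $\theta$ again. The new idea is to change the saddle at every step. Each sink is born together with a saddle whose unstable eigenvalue varies at a definite rate across the window of the sink. We show that the level sets of its invariant stay in the window, and that it is homoclinically related to the old saddle along the whole disc.

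\section{Preliminaries}

An \emph{analytic family} is a real analytic map $F:\Omega\times W\to\R^2$, with $\Omega\subset\R^D$ and $W\subset\R^2$ open, such that each $F_t$ is a diffeomorphism of $W$ onto its image. We extend it holomorphically to a neighborhood of $\Omega\times W$ on which $F_t$ is locally invertible. A holomorphic object is \emph{real} if it commutes with complex conjugation.

Complex parameters will range near a compact set $K$ which is a polydisc, or the graph of a real holomorphic map over a polydisc. A hyperbolic periodic point, or a transversal intersection of invariant manifolds, \emph{continues along $K$} if it is real and depends holomorphically on $t$ near $K$, keeping its type. All estimates are uniform on a neighborhood of $K$. Logarithms of functions that are positive at real parameters are taken to be real there.

Given a saddle $Q$, we choose an iterate $L$ of $F_t$ which fixes $Q$ and whose eigenvalues satisfy $0<\lambda<1<\mu$ at real parameters. The notation $W^s(Q)$, $W^u(Q)$ refers to the whole orbit. Put
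$$
J_Q=-\log(\lambda\mu),\qquad \theta_Q=-\frac{\log\lambda}{\log\mu}=1+\frac{J_Q}{\log\mu}.
$$
The saddle is \emph{dissipative} if $|\lambda\mu|<1$, and \emph{strongly dissipative} if $|\lambda\mu^2|<1$. The latter holds wherever $\theta_Q$ is real and larger than $2$.

\begin{definition}\label{indep}
$F$ has \emph{independent eigenvalues} if, for every saddle of every $F_t$, the map $t\mapsto(\lambda,\mu)$ has rank two on a dense subset of a neighborhood of that parameter.
\end{definition}

The next lemma is a holomorphic form of estimates going back to Shilnikov; compare \cite{GS,MPT}.

\begin{lemma}\label{local}
Let $Q$ be a dissipative saddle which continues along $K$. There are $\delta<1/2$ and real holomorphic coordinates near $Q$ in which the local invariant manifolds are the axes, $L$ is linear on them, and the following holds. For $|X|,|y'|<\delta$ there is an orbit of length $n$ from $(X,H_n(X,y'))$ to $(x',y')$, holomorphic in $(X,y',t)$, with
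$$
H_n=\mu^{-n}y'\,(1+O(\mu^{-n})),\qquad x'=\lambda^nX\,(1+O(\mu^{-n})).
$$
Along it, $\det DL^n=(\lambda\mu)^n(1+O(\mu^{-n}))$.
\end{lemma}

\begin{proof}
After straightening and linearizing the invariant curves, $L=(\lambda x(1+A),\mu y(1+B))$ with $A(x,0)=B(0,y)=0$. Multiply $x$ by $\prod_{k\ge1}(1+A(0,\mu^{-k}y))^{-1}$ and $y$ by $\prod_{k\ge0}(1+B(\lambda^kx,0))$. In the new coordinates $A$ and $B$ vanish on both axes, so they are $O(xy)$, and $\det DL=\lambda\mu(1+O(xy))$. The orbit is a solution of
$$
x_k=\lambda^kX\prod_{i<k}(1+A(x_i,y_i)),\qquad y_k=\mu^{k-n}y'\prod_{k\le i<n}(1+B(x_i,y_i))^{-1}.
$$
On sequences with $|x_k|\le2\delta|\lambda|^k$ and $|y_k|\le2\delta|\mu|^{k-n}$ we have $\sum|x_ky_k|=O(\delta^2|\mu|^{-n})$. Hence, for small $\delta$, the right-hand sides define a contraction in the corresponding weighted norm. The estimates follow.
\end{proof}

By Rouch\'e's theorem we obtain a uniform inclination lemma. If a disc crosses the $x$-axis transversally at $(x_1,0)$, and another crosses the $y$-axis transversally at $(0,y_1)$, then the $j$-th image of the first and the $n$-th preimage of the second contain graphs
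\begin{equation}\label{incl}
x=\lambda^j(x_1+o(1)),\quad |y|<\delta,\qquad\text{and}\qquad y=\mu^{-n}(y_1+o(1)),\quad |x|<\delta.
\end{equation}

\begin{definition}
A \emph{fold} of $Q$ is an iterate $T=(X,Y)$ of $F_t$ which, at the point $(x,y_0+u)$, has the form
$$
X=x_0+O(|x|+|u|),\qquad Y=s+\alpha u^2+\kappa x+O(|u|^3+|xu|+|x|^2).
$$
Here $s,\alpha,\kappa,x_0,y_0$ are real holomorphic functions of $t$, and the last four do not vanish. The function $s$ is the \emph{splitting}.
\end{definition}

Composing with iterates of $L$, we may assume that $x_0,y_0$ are as small as we wish. A quadratic homoclinic tangency is a zero of a splitting. It \emph{unfolds generically} if $ds\ne0$ there. The \emph{Newhouse domain} $\mathcal N$ is the interior of the closure of the set of parameters at which a dissipative saddle has such a tangency.

Let $x=\varphi(y)$ and $y=\psi(x)$ be graphs with $|\varphi|,|\psi|\le\epsilon$. Along the first one, the function $Y-\psi(X)$ has a single critical point near $u=0$, with critical value
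\begin{equation}\label{split}
s+\kappa\varphi(y_0)-\psi(x_0)+O(\epsilon^2).
\end{equation}
We call this the splitting between the two graphs. Near its zero set it equals, up to a nonvanishing factor, the discriminant of the two intersection points, which does not depend on coordinates. Thus, if the graphs lie in $W^u(Q')$ and $W^s(Q')$ for some saddle $Q'$, it is a nonvanishing multiple of the splitting of a fold of $Q'$ near its zero set. Such functions are also called \emph{splittings of $Q'$}.

Two saddles are \emph{related along $K$} if the unstable manifold of each crosses the stable manifold of the other transversally, at nonperiodic points which continue along $K$. By \eqref{incl} this relation is transitive for dissipative saddles. A fold is \emph{admissible} if a transversal homoclinic orbit, through points $(0,y_1)$ and $(x_1,0)$, continues along $K$, with $|y_1|>|y_0|$ everywhere and $y_1/y_0>0$ at real parameters. In that case
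\begin{equation}\label{signs}
\text{the functions }\eta-y_0,\ \ \eta\in\{0,y_1\},\ \text{ do not vanish and have opposite signs}
\end{equation}
at real parameters, and they do not vanish at complex parameters either.

\begin{lemma}\label{transfer}
Let $Q,Q'$ be dissipative saddles related along $K$. The splitting of a fold of $Q$ is a uniform limit, near $K$, of splittings of $Q'$ whose folds are admissible.
\end{lemma}

\begin{proof}
Let $q$ be the given point of $W^u(Q')\cap W^s(Q)$. By \eqref{incl}, iterates of an arbitrarily small disc of $W^u(Q')$ around $q$ converge to $W^u_{loc}(Q)$, and pieces of $W^s(Q')$ converge to $W^s_{loc}(Q)$. The convergence of the splittings follows from \eqref{split}. The same iterates cross $W^s(Q')$ transversally, near the given point of $W^u(Q)\cap W^s(Q')$. So the new fold and a transversal homoclinic orbit of $Q'$ both start arbitrarily close to $q$. Iterating backwards to $W^u_{loc}(Q')$, we get points $y_0,y_1$ whose ratio is close to $1$. Now replace $y_0$ by its preimage under a large iterate.
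\end{proof}

We refer to \cite[Chapter 4]{PT} for the thickness of Cantor sets. A horseshoe $\Lambda\ni P$ is \emph{thick} on a set of real parameters if there are Cantor sets $C^s\subset\Lambda\cap W^s_{loc}(P)$ and $C^u\subset\Lambda\cap W^u_{loc}(P)$ whose continuations, in the linearizing coordinates, have a product of thicknesses bounded below by a constant larger than $1$. We use the following classical results.

\begin{theorem}\label{newhouse}
Suppose that a dissipative saddle $P$ has a quadratic homoclinic tangency which unfolds generically at $t_0$.
\begin{enumerate}
\item At parameters arbitrarily close to $t_0$, some strongly dissipative saddle has such a tangency.
\item At parameters arbitrarily close to $t_0$, the continuation of $P$ has such a tangency and belongs to a horseshoe which is thick for all nearby parameters.
\end{enumerate}
\end{theorem}

Part (1) comes from the convergence of rescaled return maps to $(x,y)\mapsto(y,y^2+c)$: the saddle is the continuation of the fixed point with multiplier $4$ at $c=-2$. See \cite[Chapters 3 and 6]{PT} and \cite{GST}. Part (2) is Newhouse's theorem for families, together with the continuity of thickness. See \cite{N2,Ro}, \cite[Chapter 6]{PT} and the account in \cite[Section 2]{BB1}.

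We need the persistence of tangencies in a localized form.

\begin{lemma}\label{gap}
Let $\Lambda\ni P$ be a horseshoe which continues holomorphically, with its local invariant manifolds, over a polydisc $\mathcal U$, and is thick at the real points of $\mathcal U$. Let $s$ be the splitting of a fold of $P$ defined near $K\subset\mathcal U$, and let $t_*\in K$ be a real zero of $s$ with $ds\neq0$. There is a real neighborhood $U$ of $t_*$ such that, for every $\epsilon>0$, some real holomorphic function $\tilde s$, $\epsilon$-close to $s$ near $K$, has the following property. Each zero of $\tilde s$ in $U$ has a real neighborhood in which the zeros of those splittings of $P$ that are $\epsilon$-close to $s$ near $K$ are dense.
\end{lemma}

\begin{proof}
For $p,q\in\Lambda$ near $P$, let $s_{p,q}$ be the splitting between $W^u_{loc}(p)$ and $W^s_{loc}(q)$. It is holomorphic in $t$ and continuous in $(p,q)$, and $s_{P,P}=s$. For real $t$ near $t_*$ these local manifolds extend to $C^1$ foliations. The stable foliation and the $T$-image of the unstable one are tangent along a $C^1$ curve, transversal to both and depending continuously on $t$ \cite[Chapter 6]{PT}. The equation $s_{p,q}(t)=0$ means that the leaves of $p$ and $q$ meet this curve at the same point.

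The sets $\lambda^jC^s$ and $\mu^{-j}C^u$ have the same thicknesses as $C^s$ and $C^u$, and they tend to $P$. So, for $j$ large and $t$ in a fixed neighborhood $U$, their leaves cut the curve in two Cantor sets whose product of thicknesses exceeds $1$. Take $\tilde s=s_{p_0,q_0}$, where $p_0\in\lambda^jC^s$ and $q_0\in\mu^{-j}C^u$ are not extreme points of these sets. At a zero of $\tilde s$, each of the two Cantor sets has a point strictly between two points of the other. This is an open condition, and it prevents either set from lying in a gap of the other. By Newhouse's gap lemma, the two sets intersect for all nearby $t$.

Thus every nearby $t$ is a zero of some $s_{p,q}$ with $p,q$ close to $P$. Approximate $p$ and $q$ by points of $\Lambda$ homoclinic to $P$. This gives a splitting of $P$, and it has a zero close to $t$ because its differential is close to $ds\ne0$.
\end{proof}

\section{Proof of the Main Results}

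Let $F$ have independent eigenvalues. We first choose a starting point.

\begin{lemma}\label{start}
Every nonempty open subset of $\mathcal N$ contains a parameter $t_0$ at which a strongly dissipative saddle $P$ lies in a thick horseshoe and has a splitting $s_0$ such that $s_0(t_0)=0$ and $(s_0,\theta_P)$ has rank two at $t_0$.
\end{lemma}

\begin{proof}
Theorem \ref{newhouse} and Lemma \ref{gap} give an open set where $P$ is strongly dissipative, lies in a thick horseshoe, and has a dense set of generically unfolding tangencies. Choose one of them at a parameter $t_1$ where $(\lambda,\mu)$, and hence $(\theta_P,\mu)$, has rank two. Let $Z=\{s=0\}$ be its locus near $t_1$. If $\theta_P$ is not constant on $Z$, we are done.

Otherwise $\theta_P-\theta_P(t_1)=gs$ with $g(t_1)\ne0$, and $\mu$ is not constant on $Z$. Take a transversal homoclinic point $(0,y_1)$ and the second graph in \eqref{incl}. By \eqref{split}, its splitting with $W^u_{loc}(P)$ vanishes on a hypersurface $Z_n\to Z$, on which $s=\mu^{-n}(y_1+o(1))$. There
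$$
\theta_P-\theta_P(t_1)=\mu^{-n}(gy_1+o(1)).
$$
Comparing two points with different $\mu$, we see that $\theta_P$ is not constant on $Z_n$ for large $n$. Choose $t_0\in Z_n$ where its restriction has nonzero differential.
\end{proof}

Take real analytic coordinates $t=(v,\tau)\in\C^2\times\C^{D-2}$ centered at $t_0$, with $v=(s_0,\theta_P-\theta_P(t_0))$. Let $\mathcal U$ be a small polydisc as in Lemma \ref{gap}, on which $P$ is strongly dissipative and whose real part lies in the given open set. Fix a small closed polydisc $\Delta\subset\C^{D-2}$ centered at $0$. A \emph{disc} is the graph $\gamma\subset\mathcal U$ over $\Delta$ of a real holomorphic map defined near $\Delta$. We write $\gamma(\tau)$ for its point over $\tau$. A \emph{tube} around $\gamma$ is the set of points over $\Delta$ whose $v$-coordinate is within a given distance, the radius, of that of $\gamma$.

\begin{definition}
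A \emph{frame} $(\gamma,s,Q)$ consists of a disc $\gamma$, a splitting $s$ of $P$ defined near $\gamma$, and a saddle $Q$ related to $P$ along $\gamma$, such that:

$(G1)$ on $\gamma$, $s=0$, $\theta_Q$ is a constant larger than $2$, and $\partial(s,\theta_Q)/\partial v$ is invertible;

$(G2)$ $\left|J_Q(\gamma(\tau))/J_Q(\gamma(0))-1\right|<1/200$ for all $\tau\in\Delta$.
\end{definition}

If $\Delta$ is small enough, then $(\{v=0\},s_0,P)$ is a frame. From now on $\Delta$ is never reduced.

\begin{remark}
By $(G1)$, the functions $(s,\theta_Q,\tau)$ are coordinates near $\gamma$. If $s'$ is real and close to $s$ near $\gamma$, and $\theta'\in\R$ is close to $\theta_Q|_\gamma$, then $\{s'=0,\ \theta_Q=\theta'\}$ is a disc close to $\gamma$ on which $(G1)$ and $(G2)$ hold. We refer to this as the \emph{stability of frames}.
\end{remark}

The construction alternates between the next two propositions.

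\begin{proposition}\label{dense}
Let $(\gamma,s,Q)$ be a frame, $\mathcal T$ a tube around $\gamma$, and $t_*$ a real point of $\gamma$ over the interior of $\Delta$. Arbitrarily close to $t_*$ there is a nonempty real open set $V\subset\mathcal T$ with the following property. For every nonempty open $V'\subset V$ there are frames $(\gamma',s',Q)$ with $\gamma'\subset\mathcal T$ and $\gamma'\cap V'\neq\emptyset$, and the values $\theta_Q|_{\gamma'}$ of these frames fill an interval.
\end{proposition}

\begin{proof}
Apply Lemma \ref{gap} with $K=\gamma$ and small $\epsilon$. The function $\tilde s$ has a real zero near $t_*$. Let $V$ be a small neighborhood of it as in that lemma. Then $V'$ contains a zero $t'$ of a splitting $s'$ of $P$ close to $s$. By the stability of frames, $\{s'=0,\ \theta_Q=\theta'\}$ is the required disc for every $\theta'$ close to $\theta_Q(t')$.
\end{proof}

\begin{proposition}\label{sink}
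Let $(\gamma,s,Q)$ be a frame and suppose that finitely many sinks continue along $\gamma$. Every tube around $\gamma$ contains the disc of a frame along which these sinks, and one more, continue.
\end{proposition}

The proof rests on two lemmas about the window of a sink. In both, $Q$ is a strongly dissipative saddle with a fold $T$ defined near $K$. Put
$$
R_n=L^n\circ T,\qquad h_n=H_n(x_0,y_0),\qquad c=\alpha\mu^{2n}(s-h_n).
$$
The \emph{$n$-th window} is the set of parameters near $K$ where $|c|<1/100$. On it,
\begin{equation}\label{sn}
s=\mu^{-n}(y_0+o(1)).
\end{equation}

\begin{lemma}\label{window}
For large $n$, the map $R_n$ has two fixed points $S_n$ and $Q_n$ which are real and holomorphic on the window. The first is a sink of period at least $n$, whose orbit passes within $o(1)$ of $Q$. The second is a saddle, and for the iterate $R_n^2$,
\begin{equation}\label{eig}
\log\mu_{Q_n}=2\log\left(1+\sqrt{1-4c}\right)+o(1),\qquad J_{Q_n}=2nJ_Q+O(1).
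\end{equation}
\end{lemma}

\begin{proof}
Use the coordinates $\xi=\lambda^{-n}x$ and $z=\alpha\mu^nu$, where $y=y_0+u$. Fix any constant $C$ and let $|\xi|\le1$, $|z|\le C|\mu|^{n/4}$. The image $(x',y_0+u')$ under $R_n$ is determined by $H_n(X,y_0+u')=Y$. Since $\mu^n(Y-h_n)\to0$, this equation has a small solution $u'$. By Lemma \ref{local} and Cauchy's estimates,
$$
H_n(X,y_0+u')=h_n+\mu^{-n}u'+O\left(|\mu|^{-2n}(|u'|+|X-x_0|)\right).
$$
Multiplying the equation by $\alpha\mu^{2n}$, we get
$$
z'=z^2+c+O\left(|\mu|^{-n}(|z|^3+|z|+|z'|)+|\lambda\mu^2|^n\right).
$$
Therefore
\begin{equation}\label{resc}
\xi'=x_0+o(1),\qquad z'=z^2+c+o(1)\,(1+|z|^2).
\end{equation}
The limit map $(\xi,z)\mapsto(x_0,z^2+c)$ has two hyperbolic fixed points, with eigenvalues $0$ and $1\mp\sqrt{1-4c}$. They give $S_n$, $Q_n$ and the first estimate in \eqref{eig}. The second estimate holds because $\det DR_n=(\lambda\mu)^n(\det DT(0,y_0)+o(1))$. Finally, the orbit of $S_n$ spends $n$ iterates of $L$ near $Q$, during which $|y|$ increases.
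\end{proof}

\begin{lemma}\label{related}
If the fold is admissible and $n$ is large, then $Q_n$ is related to $Q$ over the whole window.
\end{lemma}

\begin{proof}
By \eqref{resc}, $W^s(Q_n)$ contains a graph $z=\frac12(1+\sqrt{1-4c})+o(1)$ over $|\xi|<1$. The line $\xi=0$ is a piece of $W^u(Q)$ and crosses this graph transversally.

For the opposite connection, write $z=e^\zeta$ and $r=1/10$. Consider a holomorphic graph $\xi=\varphi(\zeta)$, with $|\varphi|<1$, over a disc $\mathbb D(\omega,r)$, where $\operatorname{Re}\omega\ge0$ and $|e^\omega|=O(|\mu|^{n/4})$. On this graph \eqref{resc} gives
$$
\zeta'=2\zeta+\mathcal E(\zeta),\qquad|\mathcal E|<1/50 .
$$
By Rouch\'e's theorem, its image contains a graph with $|\xi|<1$ over $\mathbb D(2\omega,3r/2)$, depending holomorphically on the data. For $\omega=0$ this is the usual graph transform, whose fixed point is $W^u_{loc}(Q_n)$. So $W^u(Q_n)$ contains a graph over $\mathbb D(0,3r/2)$.

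By \eqref{signs} we can choose $\eta\in\{0,y_1\}$ with $\alpha(\eta-y_0)>0$ at real parameters. Put
$$
\omega=\tfrac12\left(n\log\mu+\log(\alpha(\eta-y_0))\right).
$$
For large $N$ the disc $\mathbb D(2^{-N}\omega,r)$ lies in $\mathbb D(0,3r/2)$. Apply the previous step to the discs $\mathbb D(2^{-i}\omega,r)$, $i=N,\dots,1$. It follows that $W^u(Q_n)$ contains a graph with $|\xi|<1$ over $\mathbb D(\omega,r)$. On it,
$$
\alpha u^2=\mu^{-n}(\eta-y_0)e^{2(\zeta-\omega)},\qquad |x|\le|\lambda|^n .
$$
By \eqref{incl}, $W^s(Q)$ contains a graph $y=\psi(x)=\mu^{-n}(\eta+o(1))$; for $\eta=0$ we take the axis. Using \eqref{sn}, we find on the unstable graph
$$
\mu^n\left(Y-\psi(X)\right)=(\eta-y_0)\left(e^{2(\zeta-\omega)}-1\right)+o(1).
$$
This function has exactly one zero in $\mathbb D(\omega,r)$, and the zero is simple. It is the required transversal intersection. By uniqueness it is real and holomorphic in $t$.
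\end{proof}

\begin{proof}[Proof of Proposition \ref{sink}]
By Lemma \ref{transfer} and the stability of frames, after an arbitrarily small change of $\gamma$ we may replace $s$ by the splitting of an admissible fold of $Q$. Write $\theta=\theta_Q$ and $\theta_0=\theta|_\gamma$. We work in the coordinates $(s,\theta,\tau)$, with $(s,\theta)$ in a small bidisc around $(0,\theta_0)$ and $\tau$ in a small neighborhood of $\Delta$.

\smallskip\noindent\emph{Coordinates in the window.} By \eqref{signs}, choose $\eta\in\{0,y_1\}$ so that $E=(\eta-y_0)/(\kappa x_1)$ is positive at real parameters. Let $j=\lfloor n/\theta_0\rfloor$ and
$$
\chi=(n-j\theta)\log\mu-\log E,\qquad\text{so that}\qquad \kappa x_1\lambda^j\mu^n=(\eta-y_0)e^\chi .
$$
Given $|c|<1/100$, $|\chi|<1$ and $\tau$, the corresponding parameter solves
\begin{equation}\label{chart}
s=h_n+\frac{c}{\alpha\mu^{2n}},\qquad\theta=\frac nj-\frac{\chi+\log E}{j\log\mu}.
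\end{equation}
The right-hand sides are holomorphic and converge uniformly to $(0,\theta_0)$. By Cauchy's estimates they define a contraction in $(s,\theta)$ on a smaller bidisc. Hence $(c,\chi,\tau)$ are real holomorphic coordinates on a subset $B_n$ of the window, and $B_n$ converges to $\gamma$.

\smallskip\noindent\emph{The new tangency.} Let $\sigma$ be the splitting between the piece $x=\lambda^j(x_1+o(1))$ of $W^u(Q)$ and the piece $y=\mu^{-n}(\eta+o(1))$ of $W^s(Q)$. On $B_n$ both graphs are $O(\mu^{-n})$. By \eqref{split} and \eqref{sn},
\begin{equation}\label{sigma}
\mu^n\sigma=y_0+(\eta-y_0)e^\chi-\eta+o(1)=(\eta-y_0)(e^\chi-1)+o(1).
\end{equation}

\smallskip\noindent\emph{The new invariant.} Let $t_n\in B_n$ be the real point where $(c,\chi,\tau)=0$, and let $\rho(\tau)=J_Q(\gamma(\tau))/J_Q(\gamma(0))$. By \eqref{eig}, uniformly on $B_n$,
\begin{equation}\label{Theta}
\frac{J_{Q_n}}{J_{Q_n}(t_n)}=\rho(\tau)+o(1),\qquad
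\Theta_n:=\frac{J_{Q_n}(t_n)}{\theta_{Q_n}-1}=\frac{2\log(1+\sqrt{1-4c})}{\rho(\tau)}+o(1).
\end{equation}
Consider the equations $\mu^n\sigma=0$ and $\Theta_n=2\log2$. By \eqref{sigma} and \eqref{Theta}, they converge in the coordinates $(c,\chi,\tau)$ to a system with the unique, nondegenerate solution
$$
\chi=0,\qquad c=\tfrac14\left(1-(2^{\rho(\tau)}-1)^2\right).
$$
By $(G2)$ this solution satisfies $|c|<1/200$ for all $\tau$ near $\Delta$. So, for large $n$, the equations define a disc $\gamma_n\subset B_n$ over the whole of $\Delta$, along which $\partial(\sigma,\theta_{Q_n})/\partial v$ is invertible. On $\gamma_n$ the function $\theta_{Q_n}$ equals the constant $1+J_{Q_n}(t_n)/(2\log2)$, which is larger than $2$. This is $(G1)$ for $(\gamma_n,\sigma,Q_n)$. The first estimate in \eqref{Theta} gives $(G2)$, since the inequality in $(G2)$ is strict.

By Lemma \ref{related} and transitivity, $Q_n$ is related to $P$ along $\gamma_n$. The sink $S_n$ continues along $\gamma_n$. For large $n$ it differs everywhere from the old sinks, because these stay at a definite distance from $Q$. Fix such an $n$. Lemma \ref{transfer} and the stability of frames let us replace $\sigma$ by a splitting of $P$, with an arbitrarily small change of $\gamma_n$. This gives the required frame.
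\end{proof}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem C, part (1)]
Call $(\mathcal T,V)$ a \emph{pair of order $k$} if $\mathcal T$ is a tube of radius less than $1/(k+1)$, with $k$ specified distinct sinks continuing over its closure, and $V\subset\mathcal T$ is a nonempty real open set in which the discs of frames contained in $\mathcal T$ are dense. Proposition \ref{dense}, applied to the initial frame, gives a pair $(\mathcal T_0,V_0)$ of order $0$.

Let $(\mathcal T_k,V_k)$ have order $k$, and let $V'\subset V_k$ be any nonempty open set. Some frame has its disc in $\mathcal T_k$ and meets $V'$. By Proposition \ref{sink} we may assume that a further sink continues along this disc. Take a thin tube $\mathcal T_{k+1}$ around it, with closure in $\mathcal T_k$, and apply Proposition \ref{dense} at a point of $V'$. We obtain a pair $(\mathcal T_{k+1},V_{k+1})$ of order $k+1$, with $V_{k+1}\subset V'$, whose sinks include the previous ones.

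This defines a strategy for the second player of the Banach--Mazur game in $V_0$. In any play, the central discs of the tubes converge uniformly. Their limit $\bigcap_k\mathcal T_k$ is a graph over $\Delta$, real and holomorphic in the interior, along which all the sinks continue. So it is a Newhouse leaf, and it contains $\bigcap_kV_k$. By the Banach--Mazur theorem \cite{Ox}, the union of the Newhouse leaves is residual in $V_0$. By Lemma \ref{start}, every nonempty open subset of $\mathcal N$ contains such a set $V_0$. Hence this union is residual in $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem C, part (2)]
Let $(\tau_k)$ be a sequence of interior real points of $\Delta$ with every tail dense in the real part of $\Delta$. We build a tree of tubes, starting with a tube around the initial disc. Let $\mathcal T$ be a tube of level $k\ge1$, centered at the disc $\gamma$ of a frame with saddle $Q$. Proposition \ref{dense} gives an open set $V$ within distance $1/k$ of $\gamma(\tau_k)$. For small $\epsilon<1/k$, the set $V$ contains $m\ge\max(2,\epsilon^{-D+1/k})$ points at mutual distances larger than $3\epsilon$.

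Choose frames in $\mathcal T$ whose discs pass within $\epsilon/2$ of these points and have pairwise different values of $\theta_Q$. These discs are disjoint. Apply Proposition \ref{sink} to each, moving it very little. The tubes of level $k+1$ in $\mathcal T$ are thin tubes around the resulting discs. We take them with disjoint closures in $\mathcal T$, of radius less than $\epsilon/4$, and so that all the sinks created so far continue over them.

The points which belong to a tube of every level form a compact union of disjoint Newhouse leaves, homeomorphic to a Cantor set times $\Delta$. Let $\mathcal L$ be its real part. By the choice of $(\tau_k)$, every nonempty relatively open subset of $\mathcal L$ contains, for infinitely many $k$, at least $\epsilon^{-D+1/k}$ points at mutual distances larger than some $\epsilon<1/k$. So every such subset has upper box dimension $D$. A compact set with this property has packing dimension $D$ \cite[Chapter 3]{Fa}.
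\end{proof}

\begin{proof}[Proof of Theorem C, part (3)]
We first find two tangencies of $P$ with transversal loci. Take the fold given by Lemma \ref{start}, with splitting $s$, and a transversal homoclinic orbit through $(0,y_1)$ and $(x_1,0)$. Order the set $\{\eta,\eta'\}=\{0,y_1\}$ so that $E=(\eta'-\eta)/(\kappa x_1)$ is positive at real parameters. Define $j$ and $\chi$ as in the proof of Proposition \ref{sink}, with $Q=P$ and this $E$, and put $w=\mu^ns-\eta$. As in \eqref{chart}, the functions $(w,\chi,\tau)$ are coordinates on the set $|w|,|\chi|<1$, which converges to the initial disc.

Let $\sigma_1$ be the splitting between $W^u_{loc}(P)$ and the stable graph $y=\mu^{-n}(\eta+o(1))$. Let $\sigma_2$ be the splitting between the graphs $x=\lambda^j(x_1+o(1))$ and $y=\mu^{-n}(\eta'+o(1))$. By \eqref{split},
$$
\mu^n\sigma_1=w+o(1),\qquad\mu^n\sigma_2=w+(\eta'-\eta)(e^\chi-1)+o(1).
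$$
For large $n$, therefore, $\sigma_1$ and $\sigma_2$ have a common real zero $t_*$ near which $(\sigma_1,\sigma_2,\tau)$ are coordinates.

Apply Lemma \ref{gap} to both splittings, with $K$ a small polydisc around $t_*$ and with $\epsilon$ small. The functions $\tilde\sigma_1,\tilde\sigma_2$ have a common real zero near $t_*$. In a neighborhood $V$ of that zero there are two dense families of tangency loci of $P$. They consist of graphs $\sigma_1=\varphi(\sigma_2,\tau)$ and $\sigma_2=\psi(\sigma_1,\tau)$ respectively, defined over a fixed box and with slopes less than $1/10$.

Let $O_k$ be the open set of parameters having a sink of period at least $k$. By Lemma \ref{window}, each of our loci is a $C^1$ limit of hypersurfaces $\{c=0\}$ whose real points lie in $O_k$. So $O_k$ also contains two dense families of such graphs. In each plane $\tau=\text{const}$, every point of $V$ is then enclosed by arbitrarily small quadrilaterals with sides in $O_k$. Hence $V\setminus O_k$ meets each of these planes in a set of dimension at most $0$. By Hurewicz's theorem on maps which lower dimension, the compact subsets of $V\setminus O_k$ have dimension at most $D-2$; see \cite{En}.

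Let $\mathcal N'$ be the union of all the sets $V$ obtained in this way. By Lemma \ref{start} it is open and dense in $\mathcal N$. By the countable sum theorem \cite{En}, the set $\mathcal N'\setminus\bigcap_kO_k$ has dimension at most $D-2$. It contains all parameters in $\mathcal N'$ with finitely many sinks.

Finally, let $G\subset\mathcal N'$ be open and connected, and let $t_1,t_2\in G$ have infinitely many sinks. The set $\mathcal X=(G\cap\bigcap_kO_k)\cup\{t_1,t_2\}$ is a $G_\delta$, so it is completely metrizable. By Mazurkiewicz's theorem \cite{En}, a set of dimension at most $D-2$ disconnects no connected open subset of $\R^D$. Therefore $\mathcal X$ is connected and locally connected. A complete metric space with these two properties is arcwise connected \cite[\S50]{Ku}.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
By Theorem C, it suffices to check that the eigenvalues are independent. Equivalently, we show that the trace and determinant of $DF_t^n$ at a saddle fixed by $F_t^n$ have rank two on a dense set.

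For H\'enon maps the determinant is $b^n$. Fix all the parameters except the constant term $a$ of $p$. The saddle lies on an irreducible complex algebraic curve of periodic points, on which $a$ is unbounded. A periodic orbit satisfies $p(x_i)=x_{i+1}+bx_{i-1}$. As $|a|\to\infty$, this forces every $|x_i|$ to be comparable to $|a|^{1/d}$. The trace is then asymptotic to $\prod_ip'(x_i)$, which tends to infinity. So the trace is a nonconstant function of $a$, and the rank is two wherever its derivative in $a$ is nonzero.

For $\Poly_d$, consider the complex maps whose homogeneous part of degree $d$ vanishes only at the origin. They form a Zariski open set, over which the variety $\{(f,z):f^n(z)=z\}$ is finite. The irreducible component through our saddle dominates the parameter space. Hence it has a point over the map $(x^d+a,\,y^d+a')$, where $|a|,|a'|$ are large. This periodic point is repelling, so the variety is a smooth graph near it. Its two eigenvalues are nonconstant functions of $a$ and of $a'$ respectively. Thus the rank is two somewhere on the component, and so on a Zariski open subset of it. The complement of that subset cannot contain an open piece of the real continuation of the saddle.
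\end{proof}

\begin{remark}
The Newhouse domains in Theorems A and B are not empty, for a suitable domain in the case of $\Poly_d$. The quadratic H\'enon family has generically unfolding quadratic tangencies of dissipative saddles \cite{BMP}. They persist when small terms of higher degree are added, and Theorem \ref{newhouse} and Lemma \ref{gap} apply.
\end{remark}

\end{document}
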